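\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\FF{{\mathbb F}}
\newcommand\PR{{\mathbb P}}
\newcommand\AF{{\mathbb A}}
\newcommand\Gm{{\mathbb G_{\rm m}}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\cO{{\mathcal O}}
\newcommand\bcT{{\mathscr T}}
\newcommand\bcL{{\mathscr L}}
\newcommand\bcS{{\mathscr S}}
\newcommand\bK{{\mathbf K}}
\newcommand\SH{{\mathbf{SH}}}
\newcommand\MGL{{\rm MGL}}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Hilb{Hilb}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Map{Map}
\DeclareMathOperator*\colim{colim}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}

\begin{document}

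\title[Symmetric powers and Eilenberg--MacLane spaces over $\ZZ$]{Symmetric powers and motivic Eilenberg--MacLane spaces over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that unique factorization of zero-cycles gives an Euler product, which expresses geometric symmetric powers through categorical ones. For affine space its factors are built from Tate spheres, by a construction that is the same in all characteristics. We deduce that the motivic Eilenberg--MacLane spaces $K(A(n),m)$, $m\geq 2n>0$, are stably cellular over $\Spec\ZZ$. Over every field and every discrete valuation ring of mixed characteristic, their mod $p$ motives are sums of the same Tate motives as in characteristic zero, even when $p$ is the residue characteristic. This computes the groups of unstable operations in motivic cohomology over such rings.
\end{abstract}

\maketitle
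\tableofcontents

\section{Introduction}

The Dold--Thom theorem builds Eilenberg--MacLane spaces out of symmetric powers of spheres, and so turns the search for cohomology operations into a geometric problem. Voevodsky followed this route in \cite{V2}, and computed the motives of the motivic Eilenberg--MacLane spaces $K(A(n),m)$, $m\geq 2n$, over a field of characteristic zero. He used geometric symmetric powers, which are quotients of schemes. Gorchinskiy and Guletski\u\i\ \cite{GG} studied categorical symmetric powers $\Sym^a$, which are quotients of sheaves and behave well over any base. In the appendix to their paper they ask how the two constructions are related.

Outside characteristic zero, inseparable points make the geometry of cycles harder. Hoyois, Kelly and {\O}stv{\ae}r \cite{HKO} handled coefficients prime to the characteristic by alterations. At the characteristic, Steenrod operations were constructed in \cite{FS} and \cite{AE}. Bachmann and Hopkins \cite{BH} have recently determined the motives of the spaces $K(\ZZ_{(p)}(n),2n)$ over fields of characteristic $p$, and deduced the Hopkins--Morel isomorphism over every base. They point out that no geometric model suitable for the computation was known. Their substitute is made of norms and is specific to characteristic $p$. Thus the two known computations use different models, and neither model applies over $\ZZ_{(p)}$.

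In this paper we answer the question from \cite{GG} in the cdh topology, and use the answer to construct one model over $\ZZ$. For a quasi-projective scheme $X$ over a base $S$, let $X^+$ be its one-point compactification. Let $C_d(X)$ be the pointed sheaf of effective zero-cycles of degree $d$, and $P_e(X)$ the pointed sheaf of closed points of degree $e$. Precise definitions are in Sections \ref{prelim} and \ref{euler}.

\begin{thA}
The sheaf $C_d(X)$ has a finite filtration, beginning with $\Sym^d(X^+)$, whose associated graded is
$$
\bigvee_{a_1+2a_2+\dots+da_d=d}\Sym^{a_1}(P_1(X))\wedge\dots\wedge\Sym^{a_d}(P_d(X))\;.
$$
If $S$ is a $\QQ$-scheme, then $C_d(X)$ is the geometric symmetric power $(X^d/\Sigma_d)^+$.
\end{thA}

On points over a finite field this is the Euler product for the zeta function. Its proof is elementary. What makes it useful is that it can be solved for the factors $P_e$. Monic polynomials of a given degree form an affine space, so irreducible ones are built from Tate spheres, by induction on the degree. A closed point of $\AF^n$ is a triangular system of $n$ irreducible polynomials, so the same holds for $P_e(\AF^n)$. Separability never enters. This leads to our two main results.

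\begin{thB}
Let $A$ be an abelian group, $n\geq1$ and $m\geq 2n$. Over $\Spec\ZZ$, the suspension spectrum of $K(A(n),m)$ is equivalent to that of the $(m-2n)$-fold delooping of the sheaf of zero-cycles on $\AF^n$ with coefficients in $A$. It is built from the spheres $S^{2j,j}$, $j\geq n$, by colimits and extensions. Over an arbitrary field, $K(A(n),m)$ is stably cellular in the larger range $m>n$.
\end{thB}

\begin{thC}
Let $D$ be a field or a discrete valuation ring of mixed characteristic, and let $p$ be any prime. If $A$ is finitely generated and $m\geq 2n>0$, then the mod $p$ motive of $K(A(n),m)$ over $D$ is a direct sum of Tate motives. Their bidegrees and multiplicities are those found by Voevodsky over $\QQ$.
\end{thC}

Over fields, the computations in Theorem C go back to \cite{V2}, \cite{HKO} and \cite{BH}. To our knowledge, Theorem A, the cell structure over $\ZZ$, and Theorem C in mixed characteristic are new. We do not use \cite{BH}, so we also obtain a second, short proof of their integral Hopkins--Morel theorem. Two limits should be noted. Our comparison of spaces holds after $\PR^1$-stabilization. The splitting in Theorem C is proved over each local ring of $\ZZ$, and not over $\ZZ$ itself.

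The paper is organized as follows. Section \ref{prelim} introduces sheaves which are controlled by their points over fields. With them we prove the Euler product (Theorem \ref{eulerthm}) and construct the cells (Theorem \ref{cells}). The sheaf of zero-cycles on $\AF^n$ turns out to differ from the sphere $S^{2n,n}$ by cells of higher weight (Proposition \ref{bottom}), which gives a map from it to the motivic complex. This map is an equivalence over $\QQ$ and has a section over each $\FF_\ell$ (Proposition \ref{fibres}). A purity argument shows that such a map is an equivalence over $\ZZ$ (Proposition \ref{purity}). We then pass from complexes to spaces (Theorem \ref{main} and Corollary \ref{range}), and split the motive (Theorem \ref{operations}). The last assertion of Theorem A is proved in the appendix.

Several ideas have earlier sources. Stratifying polynomials by factorization type goes back to Gauss's count of irreducible polynomials, and is used in topology in \cite{Ch}. Proposition \ref{bottom} is an integral form of the estimate behind Voevodsky's computation of the zero slice \cite{V1}. The use of purity to compare characteristics follows Frankland and Spitzweck \cite{FS}. We also rely on the theorem of Bachmann, Elmanto and Morrow \cite{BEM} recalled in Section \ref{generic}.

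\section{Preliminary results}\label{prelim}

Let $S$ be a Noetherian scheme of finite Krull dimension. Until Section \ref{generic}, a sheaf is a cdh sheaf on separated $S$-schemes of finite type. For a ring $R$ over $S$, let $F(R)$ be the colimit of $F(U)$ over all factorizations $\Spec R\to U\to S$. When $V$ runs over henselian valuation rings, including fields, the functors $F\mapsto F(V)$ form a conservative family of points \cite{GK}. They also detect equivalences of sheaves of spaces or spectra, because the cdh topos of $S$ is hypercomplete \cite{EHIK}.

Call a sheaf of sets $F$ {\it valuative} if $F(V)\to F(K)$ is bijective for each henselian valuation ring $V$ with fraction field $K$. Proper $S$-schemes are valuative. So are finite limits, colimits and images of valuative sheaves, and the result of applying to a valuative sheaf a functor of sets which preserves filtered colimits.

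\begin{lemma}\label{fields}
A map of valuative sheaves is an isomorphism, or an epimorphism, if and only if it is so over every field. Two epimorphisms $E\to F$ and $E\to G$ of valuative sheaves which define the same equivalence relation on $E(K)$, for every field $K$, induce an isomorphism $F\simeq G$.
\end{lemma}

\begin{proof}
The first assertion is checked on stalks. In the second, $E\times_FE$ and $E\times_GE$ are the same subsheaf of $E\times E$.
\end{proof}

For a projective $S$-scheme $P$, let $c(P)$ be the sheaf $c(P/S,0)$ of relative zero-cycles of Suslin and Voevodsky \cite{SV}. It is a cdh sheaf of abelian groups, with push-forwards and external products. A finite flat subscheme has a cycle, so there are maps $\Hilb^e(P/S)\to c(P)$. A finite correspondence from a regular scheme is also a relative cycle. For a field $K$, the group $c(P)(K)$ is free on the closed points of $P_K$.

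The sheaf $c(P)$ is valuative. Indeed, a relative cycle over an integral scheme is determined by its generic fibre, so $c(P)(V)\to c(P)(K)$ is injective. It is surjective because a closed point of $P_K$ is a $K$-point of a Hilbert scheme, which is proper.

Let $X=P\smallsetminus\partial$, where $\partial$ is closed in $P$. Put
$$
X^+=P_+/\partial_+\;,\qquad \cZ(X)=c(P)/c(\partial)\;.
$$
These sheaves are valuative. Their $K$-points are $X(K)_+$ and the group of zero-cycles on $X_K$. Any two compactifications are dominated by a third, so neither sheaf depends on $P$, by Lemma \ref{fields}. We write $T^j=(\AF^j)^+$ and $\cZ_n=\cZ(\AF^n)$. Then $T^1=(\PR^1,\infty)$ and $T^i\wedge T^j\simeq T^{i+j}$.

\section{The Euler product}\label{euler}

Here we filter zero-cycles by their degree and by the number of their prime factors. Cycles with signs will be needed later, so we treat them along with effective ones.

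For a zero-cycle $z=\sum n_xx$ on $X_K$, put
$$
\|z\|=\sum|n_x|\,[K(x):K]\;,\qquad \nu(z)=\sum|n_x|\;.
$$
Given positive integers $e_1,\dots,e_s$ and a choice of signs, there is a map
\begin{equation}\label{sum}
\prod_{i=1}^s\Hilb^{e_i}(P/S)\longrightarrow\cZ(X)\;,\qquad (Z_i)\mapsto\sum\pm[Z_i\cap X]\;.
\end{equation}
For $d\geq1$ and $1\leq r\leq d+1$, let $F_d^r$ be the union of the images of those maps \eqref{sum} for which either $\sum e_i<d$, or $\sum e_i=d$ and $s\geq r$. The empty product is allowed. This is a valuative subsheaf of $\cZ(X)$, and
$$
F_d^r(K)=\{z\;|\;\|z\|<d\,,\ \text{or}\ \|z\|=d\ \text{and}\ \nu(z)\geq r\}\;.
$$
To see this, note that a cycle in the image of \eqref{sum} has norm $\sum e_i$ only if nothing cancels or lies in $\partial$, and then $\nu\geq s$. Conversely, every cycle is a signed sum of closed points.

We have $F_1^2=0$ and $F_{d+1}^{d+2}=F_d^1$, so the $F_d^r$ form an exhaustive chain. Define $E_d^r$ in the same way, using only plus signs, and put
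$$
C_d(X)=E_d^1/E_d^{d+1}\;,\qquad P_d(X)=E_d^1/E_d^2\;.
$$
These are quotients of pointed sheaves of sets. Apart from the base point, their $K$-points are the effective cycles of degree $d$ on $X_K$ and the closed points of degree $d$ on $X_K$. A closed point goes to the base point of $P_d(X)$ if it ceases to be integral after a field extension. Note that $P_1(X)=X^+$.

For a pointed set $I$, let $\Sym^a(I)=I^{\wedge a}/\Sigma_a$. Let $\tilde\ZZ[I]$ be the free abelian group on $I$ modulo the base point. Let $\Phi^a(I)$ be the set of elements $\sum n_ii$ of $\tilde\ZZ[I]$ with $\sum|n_i|\leq a$, in which those with $\sum|n_i|<a$ are collapsed to a point. Both functors preserve filtered colimits, and we apply them to pointed sheaves. Then $\Sym^a$ is the categorical symmetric power of \cite{GG}. Factors with $a=0$ are omitted from smash products.

\begin{theorem}\label{eulerthm}
For $1\leq r\leq d$ there are isomorphisms
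$$
E_d^r/E_d^{r+1}\simeq\bigvee\bigwedge_e\Sym^{a_e}(P_e(X))\;,\qquad
F_d^r/F_d^{r+1}\simeq\bigvee\bigwedge_e\Phi^{a_e}(P_e(X))\;,
$$
where the wedges run over sequences $(a_e)$ with $\sum a_e=r$ and $\sum ea_e=d$.
\end{theorem}

\begin{proof}
Consider the second isomorphism. Let $H$ be the disjoint union of the sources of all maps \eqref{sum} with $s=r$ and $\sum e_i=d$. Then $H_+$ maps onto the left hand side. It also maps onto the right hand side: send $Z_i$ to $P_{e_i}(X)$, and take the signed sum of the terms of each degree.

On either side, a $K$-point $(Z_i)$ goes to the base point unless each $Z_i$ is a reduced closed point of $X_K$ and no point occurs with both signs. Two of the remaining tuples have the same image if and only if they give the same cycle. Lemma \ref{fields} applies. The first isomorphism is proved in the same way, without signs.
\end{proof}

\section{Cells on the sheaves of zero-cycles}

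We now solve the Euler product for its factors when $X=\AF^n$. The main step, Proposition \ref{step}, is the case of a line over a varying finite extension of the base field.

For a pointed sheaf $\Theta$ and $w\geq0$, let $\bcT_w(\Theta)$ be the smallest class of sheaves of spectra which contains $\Sigma^\infty(\Theta\wedge T^j)$ for all $j\geq w$ and is closed under colimits and extensions. Here $\Sigma^\infty$ is the ordinary $S^1$-suspension spectrum, and $\AF^1$ is not contracted. We say that a pointed sheaf lies in this class if its suspension spectrum does. Write $\bcT_w=\bcT_w(S^0)$, and let $\bcL_w$ be the localizing subcategory generated by $\bcT_w$.

An inclusion of pointed sheaves and its quotient give a cofibre sequence. Hence a sheaf lies in $\bcT_w(\Theta)$ if it has an exhaustive increasing filtration whose quotients do. Also,
\begin{equation}\label{trans}
\Theta'\in\bcT_v(\Theta)\quad\Longrightarrow\quad\bcT_w(\Theta')\subset\bcT_{v+w}(\Theta)\;.
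\end{equation}

\begin{lemma}\label{functors}
Let $\Theta$ be a quotient of $S^0$. Pointed sheaves in $\bcT_w(\Theta)$ are closed under smash products and finite products. Let $\Phi$ be an endofunctor of pointed sets which preserves the point and filtered colimits. If a pointed sheaf of sets $F$ lies in $\bcT_w(\Theta)$, then so does $\Phi(F)$.
\end{lemma}

\begin{proof}
Closure under smash products follows from $\Theta\wedge\Theta\simeq\Theta$. The suspension spectrum of $F\times F'$ is the sum of those of $F$, $F'$ and $F\wedge F'$.

Consider functors from finite pointed sets to connective spectra which send the point to zero. Their $\infty$-category is generated under colimits by the functors $I\mapsto\Sigma^\infty I^k$, $k\geq1$, since these corepresent the evaluations. Extend such a functor to all pointed sets by filtered colimits, apply it to the sections of $F$, and sheafify. This operation preserves colimits. It takes the generators to the spectra $\Sigma^\infty F^k$, which lie in $\bcT_w(\Theta)$, and it takes $\Sigma^\infty\Phi$ to $\Sigma^\infty\Phi(F)$.
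\end{proof}

Let $B$ be a projective $S$-scheme and $N\subset B$ a valuative subsheaf. A point of $B(K)\smallsetminus N(K)$, where $K$ is a field, will be called {\it good}. We write $B/N$ for $B_+/N_+$. A {\it family of fields of degree $q$} is a triple $(B,N,W)$, where $W\to B$ is finite locally free of rank $q$, such that
\begin{itemize}
\item[(a)] the fibre of $W$ over each good point is the spectrum of a field;
\item[(b)] all good points lie in an open subscheme $U\subset B$ over which $\cO_W$ is a free module.
\end{itemize}

Given such a family and $e\geq1$, let $B'=\Hilb^{qe}(\PR^1_W/B)$, with universal subscheme $W'$. Let $N'\subset B'$ be the union of the preimage of $N$, the closed locus where $W'$ meets $\infty$, and the images of $\Hilb^j(W'/B')$ for $0<j<qe$. A nonzero finite algebra over a field is itself a field if and only if it has no proper nonzero quotient. Hence a good point of $B'$ is a good point $b$ of $B$, together with a monic irreducible polynomial of degree $e$ over the field $\cO(W_b)$.

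\begin{proposition}\label{step}
The triple $(B',N',W')$ is a family of fields of degree $qe$, and $B'/N'$ lies in $\bcT_q(B/N)$.
\end{proposition}

\begin{proof}
Condition (a) is clear. For (b), take the open subscheme over $U$ on which $W'$ misses $\infty$ and $1,x,\dots,x^{e-1}$ is a basis of $\cO_{W'}$ over $\cO_W$.

For the second assertion we work over the base $B$. Let $\Theta=B/N$, viewed as a pointed sheaf over $B$. It is a quotient of $S^0$, equal to $S^0$ at good points and trivial at all other field-valued points. Write $C_d$ and $P_d$ for the sheaves of the $B$-scheme $\AF^1_W$. The sheaf $\Theta\wedge P_d$ is trivial unless $q$ divides $d$. We claim that
\begin{equation}\label{monic}
\Theta\wedge C_{qe}\simeq\Theta\wedge T^{qe}\;.
\end{equation}
A basis of $\cO_W$ over $U$ identifies $\PR^{qe}_U$ with the space of binary forms
$$
f=tx^e+\sum_{i<e}a_ix^iy^{e-i}\;,\qquad t\in\cO_U\;,\quad a_i\in\cO_W\;.
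$$
Let $\Omega\subset\PR^{qe}_U$ be the open set over which the zero scheme of $f$ in $\PR^1_W$ is finite. The fibres of $\PR^1_W\to B$ are Cohen--Macaulay curves. So over $\Omega$ this zero scheme is a relative Cartier divisor of degree $qe$, and we get a morphism $\Omega\to B'$. Let $\Gamma$ be the closure of its graph in $\PR^{qe}_B\times_BB'$. The two projections give maps from $\Gamma_+$ to the two sides of \eqref{monic}.

Let $b\in B(K)$. If $b$ is not good, both sides are trivial at $b$. If $b$ is good, a $K$-point of $\PR^{qe}$ gives a nonzero form over the field $\cO(W_b)$, so it lies in $\Omega$. Thus $\Gamma_b(K)=\PR^{qe}(K)$. The forms with $t=0$ vanish at $\infty$ and go to the base point on both sides. The others are the monic polynomials of degree $e$ over $\cO(W_b)$, and they correspond bijectively to effective cycles of degree $qe$ over $K$. Lemma \ref{fields} proves \eqref{monic}.

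Next we show, by induction on $e$, that $\Theta\wedge P_{qe}\in\bcT_q(\Theta)$. By Theorem \ref{eulerthm}, this sheaf is the quotient of $\Theta\wedge C_{qe}$ by a subsheaf with a finite filtration. The quotients of the filtration are wedges of smash products of the sheaves
$$
\Theta\wedge\Sym^a(P_{qe'})\simeq\Sym^a(\Theta\wedge P_{qe'})\;,\qquad e'<e\;.
$$
They lie in $\bcT_q(\Theta)$ by induction and Lemma \ref{functors}. So does $\Theta\wedge C_{qe}$, by \eqref{monic}. This completes the induction.

Finally, apply the left adjoint to the restriction of pointed sheaves from $S$ to $B$. It collapses the base point section, and extends to a colimit-preserving functor on sheaves of spectra. It sends $\Theta\wedge T^j$ to $(B/N)\wedge T^j$, and it sends $\Theta\wedge P_{qe}$ to $B'/N'$ by Lemma \ref{fields}.
\end{proof}

The {\it type} of a closed point $(x_1,\dots,x_n)$ of $\AF^n_K$ is the sequence $\tau=(d_1,\dots,d_n)$, where $d_i=[K(x_1,\dots,x_i):K]$. Put $d_0=1$. Start with the family $(S,\emptyset,S)$ and apply Proposition \ref{step} $n$ times, with $e=d_i/d_{i-1}$ at the $i$-th step. We get a family $(B_\tau,N_\tau,W_\tau)$ with $W_\tau\subset(\PR^1)^n\times B_\tau$. Its good $K$-points are exactly the closed points of $\AF^n_K$ of type $\tau$. By \eqref{trans},
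\begin{equation}\label{weight}
B_\tau/N_\tau\in\bcT_{d_0+d_1+\dots+d_{n-1}}\subset\bcT_n\;.
\end{equation}

An arbitrary $K$-point of $B_\tau$ is a tower of finite subschemes $W_i\subset(\PR^1_K)^i$ of degrees $d_i$. A closed point of $W_n\cap\AF^n$ has a type $(d_i')$ with $d_i'\leq d_i$ for all $i$. If equality holds throughout, the tower consists of the projections of that point, and so it is good. Therefore the cycle map $B_\tau\to\cZ_n$ sends $N_\tau$ to sums of points of strictly smaller types.

List all types in a sequence, in order of non-decreasing $\sum d_i$. The images of the $B_\tau$ then generate an exhaustive filtration of $\cZ_n$ by subgroups. By Lemma \ref{fields}, its quotients are the sheaves $\tilde\ZZ[B_\tau/N_\tau]$. In the same way $P_d(\AF^n)$ has a finite filtration whose quotients are the $B_\tau/N_\tau$ with $d_n=d$. We call these the {\it type filtrations}.

From now on a sheaf of abelian groups is regarded as a sheaf of spectra. Let $\mathbb SA$ be the Moore spectrum of an abelian group $A$.

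\begin{theorem}\label{cells}
Let $n\geq1$. The pointed sheaves $P_d(\AF^n)$ and $C_d(\AF^n)$ and the sheaf of spectra $\cZ_n$ lie in $\bcT_n$. So does the pointed sheaf of spaces $\Omega^\infty(\cZ_n\wedge\Sigma^s\mathbb SA)$, for every abelian group $A$ and every $s\geq0$.
\end{theorem}

\begin{proof}
For $P_d(\AF^n)$ and $\cZ_n$, use \eqref{weight} and the type filtrations. Here $\tilde\ZZ[F]$ is the smash product of $\Sigma^\infty F$ with the connective spectrum $\ZZ$. Theorem \ref{eulerthm} and Lemma \ref{functors} now give the assertion for $C_d(\AF^n)$, and for the pointed sheaf of sets $\Omega^\infty\cZ_n=\bigcup F_d^r$.

Choose a simplicial free abelian group $A_\bullet$ representing $A[s]$. The last sheaf in the theorem is the realization of $\Omega^\infty(\cZ_n\otimes A_\bullet)$. Each term is a filtered colimit of finite powers of $\Omega^\infty\cZ_n$, so it lies in $\bcT_n$.
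\end{proof}

Rational points are cycles, so there is a map $\Sigma^\infty T^n\to\cZ_n$.

\begin{proposition}\label{bottom}
The cofibre of $\Sigma^\infty T^n\to\cZ_n$ lies in $\bcL_{n+1}$.
\end{proposition}

\begin{proof}
First let $n=1$, and let $M\subset\cZ_1$ be the monoid of effective cycles. For a finite pointed set $I$, put $M[I]=M^{I\smallsetminus *}$. Addition makes this a functor of $I$. The stalks of $M$ are free commutative monoids, so $|M[S^r]|\simeq\Omega^\infty\Sigma^r\cZ_1$ for $r\geq1$. Hence
$$
\cZ_1\simeq\colim_r\Sigma^{-r}\Sigma^\infty|M[S^r]|\;.
$$
Filter the functor $M[-]$ by total degree. The first step is $I\mapsto T^1\wedge I$, and it contributes $\Sigma^\infty T^1$ to the colimit. The value of the $e$-th quotient at $I$ is a wedge of smash products $\bigwedge C_{e_i}(\AF^1)$ with $\sum e_i=e$. By \eqref{monic} for the family $(S,\emptyset,S)$, this is a wedge of copies of $T^e$. So the quotients with $e\geq2$ contribute objects of $\bcL_2$.

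For general $n$, let $G\subset\cZ_n$ be the subgroup generated by points of types $(1,\dots,1,d)$. By Lemma \ref{fields}, the external product identifies $G$ with $\tilde\ZZ[T^{n-1}]\otimes\cZ_1\simeq T^{n-1}\wedge\cZ_1$. The cofibre of $\Sigma^\infty T^n\to G$ therefore lies in $\bcL_{n+1}$. The type filtration on $\cZ_n/G$ involves only types with $d_{n-1}\geq2$, so $\cZ_n/G\in\bcT_{n+1}$ by \eqref{weight}.
\end{proof}

\section{Cellular spectra and their generic fibres}\label{generic}

This section recalls what we use from motivic homotopy theory. It then gives a criterion for a map over $\ZZ$ to be an equivalence, Proposition \ref{purity}.

Let $\SH(S)$ be the stable motivic category, made from Nisnevich sheaves on smooth schemes. Let $\underline\SH(S)$ be its analogue made from cdh sheaves on schemes of finite type. In both settings we write $\sigma$ for the functor from sheaves of spectra to the stable category, and put $\Sigma_T^\infty=\sigma\Sigma^\infty$. The functor $\sigma$ is symmetric monoidal, preserves colimits and commutes with base change. We have $\Sigma^\infty_TT^j=S^{2j,j}$. Let $\pi^*$ be the extension of Nisnevich sheaves on smooth schemes to cdh sheaves. In the following list, $D$ is a field or a Dedekind domain of mixed characteristic.

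\begin{itemize}
\item[(F1)] The functor $\SH(S)\to\underline\SH(S)$ induced by $\pi^*$ is fully faithful. The image of $E$ represents the cohomology theory defined by the pull-backs of $E$; see \cite{Ci}, \cite{Kh}. We regard this functor as an inclusion.

\item[(F2)] There is a ring spectrum $H\ZZ$, stable under base change, which is Voevodsky's over fields and represents motivic cohomology on smooth $D$-schemes \cite{Sp}. This cohomology vanishes in negative weights, and the complex $\ZZ(n)$ has no cohomology sheaves above degree $n$, \cite{Ge}. For the closed point $i$ of $\Spec\ZZ_{(\ell)}$ one has $i^!H\ZZ\simeq\Sigma^{-2,-1}H\ZZ$; see \cite{Sp}.

\item[(F3)] Over a perfect field, $H\ZZ$ is the zero slice of the sphere \cite{Le}. In particular, an endomorphism of $H\ZZ$ which preserves the unit is homotopic to the identity.

\item[(F4)] Let $\bK_n$ be the cdh sheaf of spectra over $D$ represented by $\Sigma^{2n,n}H\ZZ$, and let $K_n=\ZZ(n)[2n]$ be its restriction to smooth schemes. Then $\pi^*K_n\to\bK_n$ is an $\AF^1$-equivalence. This is the comparison of $\AF^1$-invariant and cdh-motivic cohomology in \cite{BEM}; see also \cite{EM} for fields. Thus $\sigma K_n\simeq\sigma\bK_n$.

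\item[(F5)] Over a field $k$, the homotopy $t$-structure is non-degenerate. For perfect $k$, its heart is the category of homotopy modules, $\pi_0$ of the sphere is $K_*^{MW}$, and $H\ZZ$ is connective with $\pi_0=K_*^{MW}/\eta$; see \cite{Mo1}, \cite{Mo2}.

\item[(F6)] Given $a$ and $b$, there is an $r$ such that $\pi_{a,b}(\sigma F)=0$ for every $r$-connective Nisnevich sheaf of spectra $F$ over $\ZZ$. This follows from the shifted stable connectivity theorem \cite{SS}, \cite{Dr}.
\end{itemize}

By localization and continuity, the pull-backs to the residue fields of $S$ are jointly conservative on $\SH(S)$. A spectrum is {\it cellular} if it lies in the localizing subcategory generated by the spheres $S^{a,b}$. Let $\bcS(S)\subset\SH(S)$ be the class generated by the $S^{2j,j}$, $j\geq0$, under colimits and extensions. By (F1), $\sigma$ takes $\bcT_n$ into $\Sigma^{2n,n}\bcS(S)\subset\bcS(S)$.

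\begin{lemma}\label{conservative}
If $E\in\bcS(\FF_\ell)$ and $H\ZZ\wedge E=0$, then $E=0$.
\end{lemma}

\begin{proof}
For a homotopy module $M$, put $M\langle j\rangle=[\Gm^{\wedge j},M]$. This is an exact functor of $M$, and $[\Gm^{\wedge j},\Sigma^iM]=0$ for $i\neq0$. Suppose that $M\langle j\rangle=0$ for $0\leq j\leq c$. Then the space $\Map(S^{2j,j},\Sigma^cM)$ is contractible for all $j\geq0$. Hence so is $\Map(E,\Sigma^cM)$.

The spectrum $E$ is connective. Assume $E\neq0$, and let $\Pi$ be its lowest nonzero homotopy module, in degree $c$. Let $M$ be the quotient of $\Pi$ by the submodule generated by the groups $\Pi\langle j\rangle$, $0\leq j\leq c$. The map $E\to\Sigma^cM$ is zero by the above, so $M=0$. Thus $\Pi$ is generated by these groups.

An element of $K_i^{MW}(\FF_\ell)$ maps $\Pi\langle j\rangle$ to $\Pi\langle j-i\rangle$, and $K_i^{MW}(\FF_\ell)=0$ for $i\geq2$. Therefore $\Pi\langle j\rangle=0$ for $j\leq-2$. On the other hand, $\Pi/\eta=\pi_c(H\ZZ\wedge E)=0$, so all the maps $\eta:\Pi\langle j-1\rangle\to\Pi\langle j\rangle$ are surjective. Then every $\Pi\langle j\rangle$ is zero, and so is $\Pi$. This is a contradiction.
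\end{proof}

\begin{proposition}\label{purity}
Let $f:Y\to Y'$ be a map in $\SH(\ZZ)$, with $Y\in\bcS(\ZZ)$. Suppose that $f$ becomes an equivalence over $\QQ$, and has a section over $\FF_\ell$ for every prime $\ell$. Then $f$ is an equivalence.
\end{proposition}

\begin{proof}
Let $N$ be the fibre of $f$. Work over $\ZZ_{(\ell)}$, with closed point $i$. It is enough to show that $i^*N=0$. Let $\varepsilon:i^!\to i^*$ be the canonical transformation.

We first show that $\varepsilon$ vanishes on $H\ZZ\wedge Y$. By (F2), the $H\ZZ$-module $\Sigma^{2,1}i^!H\ZZ$ has underlying spectrum $H\ZZ$. The element corresponding to the unit extends to a module map $H\ZZ\to\Sigma^{2,1}i^!H\ZZ$, which is an equivalence by (F3). The module map $\varepsilon_{H\ZZ}$ is therefore an element of $H^{2,1}(\FF_\ell,\ZZ)=0$. The functor $i^!$ preserves colimits and $Y$ is cellular, so
$$
i^!H\ZZ\wedge i^*Y\longrightarrow i^!(H\ZZ\wedge Y)
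$$
is an equivalence. It identifies $\varepsilon_{H\ZZ\wedge Y}$ with $\varepsilon_{H\ZZ}\wedge{\rm id}=0$.

The generic fibre of $H\ZZ\wedge N$ is zero, so $\varepsilon_{H\ZZ\wedge N}$ is an equivalence. By the naturality of $\varepsilon$, the map $H\ZZ\wedge i^*N\to H\ZZ\wedge i^*Y$ is zero. But $i^*N\to i^*Y$ is a split monomorphism by assumption. Hence $H\ZZ\wedge i^*N=0$. As a retract of $i^*Y$, the spectrum $i^*N$ lies in $\bcS(\FF_\ell)$, and Lemma \ref{conservative} finishes the proof.
\end{proof}

\section{Zero-cycles and motivic complexes}

We are ready to compare $\cZ_n$ with motivic cohomology. Let $S=\Spec\ZZ$ and $n\geq1$.

By (F2), the mapping spectrum from $\Sigma^\infty T^j$ to $\bK_n$ vanishes for $j>n$. By Proposition \ref{bottom}, the unit $\Sigma^\infty T^n\to\bK_n$ has a unique extension
$$
\varphi_n:\cZ_n\longrightarrow\bK_n\;.
$$
The same proposition shows that a map $T^1\wedge\cZ_n\to\bK_{n+1}$ is determined by its restriction to $T^{n+1}$. So the $\varphi_n$ carry the external products $T^1\wedge\cZ_n\to\cZ_{n+1}$ to the bonding maps of $H\ZZ$, up to homotopy. Both $\cZ_n$ and $\bK_n$ commute with base change, the first by its description on stalks and the second by (F2) and continuity.

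Over a prime field $k$, let $L_n=\ZZ_{\rm tr}((\PR^1,\infty)^{\wedge n})$. Voevodsky's spectrum is formed by the $L_n$, with external products as bonding maps. By the cancellation theorem \cite{V3}, $K_n$ is the sheafified Suslin complex of $L_n$. Restricting finite correspondences to $\AF^n$ gives a map $\lambda_n:\pi^*L_n\to\cZ_n$.

\begin{proposition}\label{fibres}
Over every prime field, $\sigma(\varphi_n\lambda_n)$ is an equivalence. Over $\QQ$, the map $\lambda_n$ is an equivalence.
\end{proposition}

\begin{proof}
The adjoint of $\varphi_n\lambda_n$ is a map $L_n\to K_n$. It extends to an endomorphism $\psi_n$ of the $\AF^1$-localization $K_n$ of $L_n$. The $\psi_n$ preserve the units and commute with the bonding maps up to homotopy. A choice of homotopies makes them the components of an endomorphism of $H\ZZ$ which preserves the unit. By (F3), each $\psi_n$ is an equivalence. Together with (F4), this gives the first assertion.

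By Zariski's local uniformization \cite{Za}, a valuation ring $V$ over $\QQ$ is a filtered union of smooth subalgebras $R$. If $V$ is henselian, then $(\pi^*L_n)(V)=\colim L_n(R)$. This group injects into the zero-cycles on $\AF^n_K$, where $K$ is the fraction field. The closure in $(\PR^1_V)^n$ of a closed point of $\AF^n_K$ is finite and flat over $V$, hence finitely presented, and so it descends to some $R$. Thus $\lambda_n$ is an isomorphism on stalks.
\end{proof}

\begin{theorem}\label{complexes}
Over $\ZZ$, the map $\varphi_n$ induces an equivalence $\sigma\cZ_n\simeq\sigma K_n$. In particular, $\sigma K_n\in\Sigma^{2n,n}\bcS(\ZZ)$.
\end{theorem}

\begin{proof}
By Theorem \ref{cells}, (F4) and Proposition \ref{fibres}, the map $\sigma\varphi_n$ satisfies the hypotheses of Proposition \ref{purity}.
\end{proof}

The following consequence was first proved by Bachmann and Hopkins \cite{BH}.

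\begin{corollary}
Over every base scheme, $H\ZZ$ is cellular and the map $\MGL/(a_1,a_2,\dots)\to H\ZZ$ is an equivalence, where the $a_i$ are homogeneous polynomial generators of the Lazard ring.
\end{corollary}

\begin{proof}
It suffices to work over $\ZZ$. The spectrum $H\ZZ=\colim\Sigma^{-2n,-n}\sigma K_n$ lies in $\bcS(\ZZ)$ by Theorem \ref{complexes}. So does $\MGL/(a_1,a_2,\dots)$, by the Schubert decomposition. The cofibre $Y$ of the map thus lies in $\bcS(\ZZ)$. It vanishes over $\QQ$ by the theorem of Hopkins, Morel and Hoyois \cite{Ho}. Apply Proposition \ref{purity} to $Y\to0$.
\end{proof}

\section{The proof of Theorem B}

It remains to pass from motivic complexes to their infinite loop spaces. The motivic Eilenberg--MacLane space over $D$ is
$$
K(A(n),m)=\Omega^\infty(K_n\wedge\Sigma^{m-2n}\mathbb SA)\;.
$$
By (F2), the sheaf of spectra in brackets is $(m-n)$-connective.

We use the Goodwillie tower of the functor $\Sigma^\infty\Omega^\infty$ on spectra \cite{Go}, \cite{AK}. It is a tower of functors $Q_r$ under $\Sigma^\infty\Omega^\infty$, with $Q_0=0$, in which the fibre of $Q_rE\to Q_{r-1}E$ is the homotopy symmetric power $(E^{\wedge r})_{h\Sigma_r}$. If $E$ is $1$-connective, then the fibre of $\Sigma^\infty\Omega^\infty E\to Q_rE$ is $r$-connective.

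We apply these functors to sheaves sectionwise, and sheafify. The description of the layers shows that $Q_r$ commutes with base change and with $\pi^*$. It also shows that $\sigma Q_r$ inverts every map which $\sigma$ inverts, and that $\sigma Q_rE$ is cellular whenever $\sigma E$ is. On connective sheaves, $\Omega^\infty$ commutes with base change and with $\pi^*$, because these functors preserve colimits and finite products.

\begin{proposition}\label{basechange}
If $m>n\geq1$, then $\Sigma_T^\infty K(A(n),m)$ over $D$ is the pull-back of the same spectrum over $\ZZ$.
\end{proposition}

\begin{proof}
Let $g:\Spec D\to\Spec\ZZ$. The map $g^*K_n\to K_n$ is inverted by $\sigma$, by (F4) over $\ZZ$ and over $D$. So it induces an equivalence on the towers $\sigma Q_r(-\wedge\Sigma^{m-2n}\mathbb SA)$. The cofibre of the comparison map of suspension spectra is therefore $r$-connective for every $r$. It vanishes over each residue field by (F5), and hence over $D$.
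\end{proof}

\begin{theorem}\label{main}
Let $n\geq1$ and $s\geq0$. There is an equivalence
$$
\Sigma_T^\infty\Omega^\infty(\cZ_n\wedge\Sigma^s\mathbb SA)\simeq\Sigma_T^\infty K(A(n),2n+s)
$$
in $\SH(\ZZ)$, and this spectrum lies in $\Sigma^{2n,n}\bcS(\ZZ)$.
\end{theorem}

\begin{proof}
Write $M=\Sigma^s\mathbb SA$, and let $Y$ and $Y'$ be the two sides. By Theorem \ref{cells}, $Y\in\Sigma^{2n,n}\bcS(\ZZ)$. Put
$$
R_r=\sigma Q_r(K_n\wedge M)\simeq\sigma Q_r(\bK_n\wedge M)\;,
$$
where the equivalence comes from (F4). The map $\varphi_n$ gives a map $Y\to\lim R_r$. The fibre of $Y'\to R_r$ is the image under $\sigma$ of an $r$-connective Nisnevich sheaf. By (F6), the map $Y'\to\lim R_r$ is an isomorphism on all groups $\pi_{a,b}$. Since $Y$ is cellular, we obtain a lift $f:Y\to Y'$.

Now pull back to a prime field. Passing to the Suslin complex induces a motivic equivalence on the infinite loop spaces of connective sheaves. So Proposition \ref{basechange} identifies $Y'$, together with its tower, with $\Sigma_T^\infty\Omega^\infty(L_n\wedge M)$ and its tower. The map $\lambda_n$ then gives a map $u:Y'\to Y$.

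The composite $fu$ covers the map $\sigma Q_r(L_n\wedge M)\to R_r$ induced by $\varphi_n\lambda_n$, which is an equivalence by Proposition \ref{fibres}. The cofibre of $fu$ is thus $r$-connective for every $r$, and $fu$ is an equivalence. Hence $f$ has a section over every prime field. Over $\QQ$ the map $u$ is an equivalence, by Proposition \ref{fibres}, and therefore so is $f$. We conclude by Proposition \ref{purity}.
\end{proof}

\begin{corollary}\label{range}
Over any field, $\Sigma_T^\infty K(A(n),m)$ is cellular for all $m>n\geq1$.
\end{corollary}

\begin{proof}
By Proposition \ref{basechange}, we may assume that the field is prime. For a motivic spectrum $E$, let $\rho E$ be the cofibre of its cellular approximation. The functor $\rho$ is exact. It preserves $r$-connective objects: by Morel's connectivity theorem, the cellular approximation of such an object can be built by attaching cells $\Sigma^i\Gm^{\wedge j}$ with $i\geq r$.

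The spectra $\sigma Q_r(K_n\wedge\Sigma^{m-2n}\mathbb SA)$ are cellular by Theorem \ref{complexes} and (F4). The maps to them from $E=\Sigma_T^\infty K(A(n),m)$ have $r$-connective fibres. So $\rho E$ is $r$-connective for every $r$, and it is zero.
\end{proof}

\section{Unstable operations in mixed characteristic}

Finally, we use the cells to carry Voevodsky's computation across the closed fibre. Fix a prime $p$, write $H=H\FF_p$, and let $H^{a,b}$ denote motivic cohomology modulo $p$.

Let $A$ be finitely generated and $m\geq2n>0$. By \cite[\S 3]{V2}, and the identification of motives with $H$-modules in characteristic zero \cite{RO}, there is an equivalence of $H$-modules
\begin{equation}\label{split}
H\wedge\Sigma_T^\infty K(A(n),m)\simeq\bigoplus_\alpha\Sigma^{a_\alpha,b_\alpha}H
\end{equation}
over $\QQ$. The next result contains Theorem C.

\begin{theorem}\label{operations}
Let $\ell$ be a prime, possibly equal to $p$. Let $D$ be a $\ZZ_{(\ell)}$-algebra which is a field or a Dedekind domain of mixed characteristic. Then \eqref{split} holds over $D$, with the same family of bidegrees. Consequently, the group of natural operations
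$$
\tilde H^m(-,A(n))\longrightarrow\tilde H^i(-,\FF_p(j))
$$
on pointed motivic spaces over $D$ is $\prod_\alpha H^{i-a_\alpha,j-b_\alpha}(D)$.
\end{theorem}

\begin{proof}
By Proposition \ref{basechange}, we may take $D=\ZZ_{(\ell)}$. The group $H^{a,b}(D)$ vanishes if $b<0$ or $a>b+1$, and in weight zero there is only $H^{0,0}(D)=\FF_p$. Moreover,
\begin{equation}\label{gersten}
H^{*,*}(D)\longrightarrow H^{*,*}(\QQ)\quad\text{is injective}.
\end{equation}
This is part of the Gersten resolution with finite coefficients \cite[Theorem 1.2]{Ge}, whose hypothesis is now the norm residue theorem. For $\ell=p$ it is immediate from localization, since $H^{*,*}(\FF_p)=\FF_p$ and the closed point is a principal divisor.

Let $M$ be the left hand side of \eqref{split} over $D$. Let $M_{>b}\to M$ be its approximation by the localizing subcategory of $H$-modules generated by the $\Sigma^{2j,j}H$ with $j>b$, and let $M_{\leq b}$ be the cofibre. These functors preserve colimits. The first one fixes $\Sigma^{2j,j}H$ for $j>b$ and kills it for $j\leq b$. By Theorem \ref{main}, we obtain three consequences.

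\begin{itemize}
\item[(i)] The tower $M_{\leq b}$ commutes with base change to $\QQ$, and is zero for $b<n$.
\item[(ii)] The fibre $M_b$ of $M_{\leq b}\to M_{\leq b-1}$ lies in the localizing subcategory generated by $\Sigma^{2b,b}H$. That subcategory is the derived category of $\FF_p$, so $M_b$ is a sum of Tate motives of weight $b$.
\item[(iii)] The module $M_{>b}$ is built from the $\Sigma^{2j,j}H$, $j>b$, by colimits and extensions. As $H^{u,v}(D)=0$ for $u>v+1$, any given homotopy group of $M_{>b}$ vanishes for large $b$. Hence $M\to\lim M_{\leq b}$ is an isomorphism on $\pi_{*,*}$.
\end{itemize}

Suppose by induction that $M_{\leq b-1}$ is a sum of Tate motives. The boundary map $M_{\leq b-1}\to\Sigma M_b$ is then a matrix with entries in $H^{*,*}(D)$. It vanishes over $\QQ$, where $M$ is split, so it vanishes by \eqref{gersten}. Thus $M_{\leq b}\simeq M_{\leq b-1}\oplus M_b$.

It follows that $M_b\to M_{\leq b}$ lifts to the limit of the tower, and so to $M$, by (ii) and (iii). The resulting map $\bigoplus_bM_b\to M$ is an equivalence on every truncation. Assertion (iii) applies to its source as well, so the map is an isomorphism on $\pi_{*,*}$. Both modules are cellular, so it is an equivalence. The bidegrees are read off over $\QQ$, and the description of the operations follows from the Yoneda lemma.
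\end{proof}

\section{Appendix: cycles and geometric symmetric powers}

We return to the two kinds of symmetric powers, and complete the proof of Theorem A.

\begin{proposition}
If $S$ is a $\QQ$-scheme, then $C_d(X)\simeq(X^d/\Sigma_d)^+$. The comparison map $\Sym^d(X^+)\to(X^d/\Sigma_d)^+$ is the inclusion of $E_d^d/E_d^{d+1}$.
\end{proposition}

\begin{proof}
The scheme $P^d/\Sigma_d$ compactifies $X^d/\Sigma_d$, and in characteristic zero its formation commutes with base change. Its $K$-points are the Galois invariant effective cycles of degree $d$ on $P_{\bar K}$. These are the effective cycles of degree $d$ on $P_K$.

Let $H$ be the disjoint union of the products $\prod\Hilb^{e_i}(P/S)$ with $\sum e_i=d$. The cycle map and the Hilbert--Chow morphism give epimorphisms from $H_+$ to $C_d(X)$ and to $(X^d/\Sigma_d)^+$. They have the same fibres over every field, so Lemma \ref{fields} applies. The comparison map is injective, and its image consists of the sums of $d$ rational points.
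\end{proof}

For projective $X$, this map is the cdh sheafification of the one considered in the appendix to \cite{GG}, with a base point added. Its cofibre is therefore filtered by the terms of Theorem A which involve closed points of degree at least two.

In positive characteristic, $C_d(X)$ and the quotient scheme differ. Take $K=\FF_2(s,t)$ and $x=(\sqrt s,\sqrt t)\in\AF^2(\bar K)$. At $(x,x)$, the orbit sum of a monomial on $\AF^2\times\AF^2$ is either zero or the square of a monomial in $x$. So $(x,x)$ defines a $K$-point of $(\AF^2)^2/\Sigma_2$. But the closed point under $x$ has degree four, and it supports no cycle of degree two. This is why the model over $\ZZ$ is made from the sheaves $C_d$.

\begin{thebibliography}{EHIK}

\bibitem[AK]{AK} S. Ahearn, N. Kuhn. Product and other fine structure in polynomial resolutions of mapping spaces. Algebr. Geom. Topol. 2 (2002).

\bibitem[AE]{AE} T. Annala, E. Elmanto. Motivic Steenrod operations at the characteristic via infinite ramification. Preprint, 2025.

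\bibitem[BEM]{BEM} T. Bachmann, E. Elmanto, M. Morrow. $\AF^1$-invariant motivic cohomology of schemes. Preprint, 2025.

\bibitem[BH]{BH} T. Bachmann, M. J. Hopkins. Motivic Eilenberg--Mac Lane spaces at the characteristic. arXiv:2611.02320.

\bibitem[Ch]{Ch} W. Chen. Stability in the cohomology of the space of complex irreducible polynomials in several variables. Int. Math. Res. Not. (2021).

\bibitem[Ci]{Ci} D.-C. Cisinski. Descente par \'eclatements en $K$-th\'eorie invariante par homotopie. Ann. of Math. 177 (2013).

\bibitem[Dr]{Dr} A. Druzhinin. Stable connectivity over a base. Preprint, 2019.

\bibitem[EHIK]{EHIK} E. Elmanto, M. Hoyois, R. Iwasa, S. Kelly. Cdh descent, cdarc descent, and Milnor excision. Math. Ann. 379 (2021).

\bibitem[EM]{EM} E. Elmanto, M. Morrow. Motivic cohomology of equicharacteristic schemes. arXiv:2309.08463.

\bibitem[FS]{FS} M. Frankland, M. Spitzweck. Towards the dual motivic Steenrod algebra in positive characteristic. arXiv:1711.05230.

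\bibitem[GK]{GK} O. Gabber, S. Kelly. Points in algebraic geometry. J. Pure Appl. Algebra 219 (2015).

\bibitem[Ge]{Ge} T. Geisser. Motivic cohomology over Dedekind rings. Math. Z. 248 (2004).

\bibitem[Go]{Go} T. Goodwillie. Calculus III: Taylor series. Geom. Topol. 7 (2003).

\bibitem[GG]{GG} S. Gorchinskiy, V. Guletski\u\i. Symmetric powers in abstract homotopy categories. Adv. Math. 292 (2016).

\bibitem[Ho]{Ho} M. Hoyois. From algebraic cobordism to motivic cohomology. J. Reine Angew. Math. 702 (2015).

\bibitem[HK\O]{HKO} M. Hoyois, S. Kelly, P. A. {\O}stv{\ae}r. The motivic Steenrod algebra in positive characteristic. J. Eur. Math. Soc. 19 (2017).

\bibitem[Kh]{Kh} A. A. Khan. The cdh-local motivic homotopy category. J. Pure Appl. Algebra 228 (2024).

\bibitem[Le]{Le} M. Levine. The homotopy coniveau tower. J. Topol. 1 (2008).

\bibitem[Mo1]{Mo1} F. Morel. The stable $\AF^1$-connectivity theorems. $K$-Theory 35 (2005).

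\bibitem[Mo2]{Mo2} F. Morel. $\AF^1$-algebraic topology over a field. Lecture Notes in Math. 2052, Springer, 2012.

\bibitem[R\O]{RO} O. R\"ondigs, P. A. {\O}stv{\ae}r. Modules over motivic cohomology. Adv. Math. 219 (2008).

\bibitem[SS]{SS} J. Schmidt, F. Strunk. Stable $\AF^1$-connectivity over Dedekind schemes. Ann. K-Theory 3 (2018).

\bibitem[Sp]{Sp} M. Spitzweck. A commutative $\PR^1$-spectrum representing motivic cohomology over Dedekind domains. M\'em. Soc. Math. Fr. 157 (2018).

\bibitem[SV]{SV} A. Suslin, V. Voevodsky. Relative cycles and Chow sheaves. In: Cycles, transfers, and motivic homology theories. Ann. of Math. Stud. 143, 2000.

\bibitem[V1]{V1} V. Voevodsky. On the zero slice of the sphere spectrum. Proc. Steklov Inst. Math. 246 (2004).

\bibitem[V2]{V2} V. Voevodsky. Motivic Eilenberg--MacLane spaces. Publ. Math. IH\'ES 112 (2010).

\bibitem[V3]{V3} V. Voevodsky. Cancellation theorem. Doc. Math., Extra volume: Suslin (2010).

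\bibitem[Za]{Za} O. Zariski. Local uniformization on algebraic varieties. Ann. of Math. 41 (1940).

\end{thebibliography}

\end{document}
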